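\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcounter{paraga}[section]
\newcommand{\paraga}{\medskip\stepcounter{paraga}\noindent{\bf\arabic{paraga}.\ }}
\def\N{\mathbb N}\def\Z{\mathbb Z}\def\R{\mathbb R}
\def\M{\mathcal M}\def\K{\mathcal K}\def\B{\mathcal B}
\def\eps{\varepsilon}

\title{\textbf{Khintchine's divergence theorem on degenerate manifolds and rectifiable curves}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the divergence half of Khintchine's theorem on simultaneous approximation holds on every $C^{1,\alpha}$ submanifold of $\R^n$, with no non-degeneracy assumption. In particular it holds on every affine subspace, as had been conjectured. It fails on some $C^1$ curves. For arbitrary rectifiable curves we obtain a substitute, whose exponent is optimal in the plane, by a resonance crossing argument taken from Hamiltonian stability theory.
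\end{abstract}

\section{Introduction}

The subject of this paper is the inequality
\[ \|qy\|<\psi(q), \qquad q\in\N,\quad y\in\M, \]
where $\M$ is a submanifold of $\R^n$, $\|\cdot\|$ is the distance to $\Z^n$ and $\psi$ is positive and non-increasing. Let $W(\psi)$ be the set of $y\in\R^n$ for which there are infinitely many solutions $q$. Khintchine (\cite{Kh}) proved that $W(\psi)$ has full measure in $\R^n$ if
\[ \sum_{q\geq1}\psi(q)^n=\infty, \]
and measure zero otherwise. One says that $\M$ is of \emph{Khintchine type for divergence} if, whenever this series diverges, almost every point of $\M$ belongs to $W(\psi)$.

This property has been studied mostly for non-degenerate manifolds, that is, manifolds which curve away from every hyperplane. It was established for planar curves by Beresnevich, Dickinson and Velani (\cite{BDV07}, see also \cite{BZ}), for analytic manifolds by Beresnevich (\cite{Be}), for curves in $\R^n$ by Beresnevich, Vaughan, Velani and Zorin (\cite{BVVZ}), and for all non-degenerate manifolds by Beresnevich and Datta (\cite{BD}). In these works, non-degeneracy serves to discard the part of $\M$ near which rational points are abnormally distributed.

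The convergence half of Khintchine's theorem does require some hypothesis, as the example of a rational hyperplane shows. For the divergence half the situation was unclear, and it has been conjectured that all affine subspaces are of Khintchine type for divergence (see \cite{RSS}). Ram\'irez, Simmons and S\"uess (\cite{RSS}) proved this for translates of coordinate subspaces of dimension at least two, and for translates of coordinate lines outside a critical Diophantine type. Huang (\cite{Hu}) treated general affine subspaces under Diophantine conditions. For arbitrary $C^2$ manifolds, there is a lower bound for the Hausdorff dimension of $\M\cap W(\psi)$ (\cite{BLVV}), and badly approximable points are known to form a null set (\cite{BDGW}). To our knowledge, the divergence theorem itself remained open even for some lines in the plane.

Our approach to rectifiable curves comes from the work of Bounemoura and Marco (\cite{BM}) on the stability of near-integrable Hamiltonian systems, which combines two facts. The first, due to Lochak (\cite{Lo}), is that resonances help: a frequency which is close to a rational subspace of small height has better simultaneous approximations. The second is that a drifting frequency describes a continuous curve, so it has to cross a rational hyperplane of controlled height. Resonances can therefore be exploited instead of removed.

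For smooth manifolds we use Minkowski's theorem and a weighted second moment argument, in which small denominators help much as resonances do above, and we show that every $C^{1,\alpha}$ manifold is of Khintchine type for divergence (Theorem~\ref{smooth}). A curve which is merely $C^1$ can steer around rational points, and the statement becomes false (Theorem~\ref{sharp}). But such a curve still has to cross rational hyperplanes, and counting the crossings gives a divergence theorem for every rectifiable curve, under the condition
\[ \sum_{q\geq1}q^{n-1}\psi(q)^{n^2}=\infty \]
(Theorem~\ref{rough}). In the plane, the exponent of this series cannot be improved.

\section{Main results}

\paraga An \emph{approximation function} is a non-increasing function $\psi:\N\to(0,\infty)$. For $\sigma\geq1$ we set
\[ S_\sigma(\psi)=\sum_{q\geq1}q^{\sigma-1}\psi(q)^{n\sigma}, \]
so that $S_1$ is Khintchine's series. Submanifolds have positive dimension and carry their induced Lebesgue measure. Our first result is the following.

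\begin{theorem}\label{smooth}
Let $0<\alpha\leq1$ and let $\M$ be a submanifold of $\R^n$ of class $C^{1,\alpha}$. If $\psi$ is an approximation function with $S_1(\psi)=\infty$, then almost every point of $\M$ belongs to $W(\psi)$.
\end{theorem}

This contains the conjecture on affine subspaces, as well as the homogeneous Lebesgue measure divergence statements recalled above.

\paraga Our second result needs no smoothness.

\begin{theorem}\label{rough}
Let $\gamma$ be a rectifiable curve in $\R^n$, parametrized by arc length. If $\psi$ is an approximation function with $S_n(\psi)=\infty$, then $\gamma(s)\in W(\psi)$ for almost every $s$.
\end{theorem}

By Fubini's theorem, the same conclusion holds on every $C^1$ submanifold. For instance, almost every point $y$ of such a manifold satisfies
\[ \liminf_{q\to\infty}\, q^{1/n}(\log q)^{1/n^2}\|qy\|=0, \]
and in particular is not badly approximable.

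\paraga The third result shows that one cannot take $\alpha=0$ in Theorem~\ref{smooth}, and that for $n=2$ one cannot replace $S_2$ in Theorem~\ref{rough} by $S_\sigma$ with $\sigma<2$.

\begin{theorem}\label{sharp}
Let $n=2$ and $1\leq\sigma<2$. There exist an approximation function $\psi$ with $S_1(\psi)=S_\sigma(\psi)=\infty$ and a $C^1$ function $F:[0,1]\to\R$ such that
\[ \big|\{x\in[0,1] \;:\; (x,F(x))\notin W(\psi)\}\big|\geq 1/2. \]
\end{theorem}

We make no claim of optimality for Theorem~\ref{rough} when $n\geq3$, and we leave open whether Theorem~\ref{smooth} holds for $C^1$ manifolds of dimension greater than one.

\paraga In the proofs of the first two theorems we may assume that $\psi$ tends to zero, since otherwise $W(\psi)=\R^n$ by Dirichlet's theorem. Put $\delta_k=2^{-k}$ and define the integer $\ell(q)$ by
\[ \delta_{\ell(q)}\leq\psi(q)<2\delta_{\ell(q)}. \]
For each \emph{level} $k\geq\ell(1)$, let
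\[ Q_k=\max\{q \;:\; \psi(q)\geq\delta_k\},\qquad \kappa_k=Q_k\delta_k^n. \]
Grouping the integers $q$ according to $\ell(q)$ gives $S_\sigma(\psi)\leq2^{n\sigma}\sum_k\kappa_k^\sigma$. Given $\tau>0$, we call a level \emph{$\tau$-admissible} if $\kappa_k\geq\delta_k^\tau$. The other levels contribute a finite amount to the sum, so
\begin{equation}\label{levels}
S_\sigma(\psi)=\infty \quad\Longrightarrow\quad \sum_{k\ \tau\text{-admissible}}\kappa_k^\sigma=\infty .
\end{equation}
We shall also use the open sets
\[ A(Q,\delta)=\{y\in\R^n \;:\; \|qy\|<\delta \text{ for some } 1\leq q\leq Q\}. \]
A point $y$ lying in infinitely many of the sets $A(Q_k,\delta_k)$ belongs to $W(\psi)$. Indeed, either the corresponding integers $q$ are unbounded, or $y$ is rational.

\paraga Throughout, $|\cdot|$ denotes the supremum norm of a vector and the Lebesgue measure of a set. The radius of a cube is half its side. We write $X\ll Y$ if $X\leq CY$, where $C$ depends only on $n$, on the constant $L$ in Section~3, and on the integer $N$ in Section~5.

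\section{The smooth case}

The proof of Theorem~\ref{smooth} has two ingredients. The first, as in \cite{BLVV}, is Minkowski's theorem applied along the tangent space. It provides, near every point of $\M$, a rational point close to $\M$, but its denominator may be much smaller than expected. This is the resonant situation, and it is the one usually discarded. The second ingredient is the observation that a small denominator yields a larger set of solutions. With suitable weights, this gain makes the second moment argument of ubiquity theory (\cite{BDV06}) work with all denominators kept.

\paraga The statement is local and invariant under permutations of the coordinates. So we assume that $\M$ is the graph of a map $f:\Omega\to\R^m$, where $\Omega$ is an open cube of $\R^d$ and $d+m=n$, and that
\[ |f(x')-f(x)|\leq L|x'-x|,\qquad |f(x')-f(x)-Df(x)(x'-x)|\leq L|x'-x|^{1+\alpha}. \]
Put
\[ c=(L+3)^{-1},\qquad \rho_k=\big(Q_k(c\delta_k)^m\big)^{-1/d}=\delta_k(c^m\kappa_k)^{-1/d}. \]
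In this section admissible means $(\alpha/4)$-admissible. For such levels $\rho_k\ll\delta_k^{1-\alpha/4}$, hence $\rho_k^{1+\alpha}=o(\delta_k)$.

Given $1\leq q\leq Q_k$ and $p\in\Z^d$, consider the closed cubes $\beta$ and $\beta^*$ with centre $p/q$ and respective radii
\[ \rho_k/q \qquad\text{and}\qquad r(q)=c\,\delta_{\ell(q)}/q. \]
We call $\beta$ a \emph{$k$-cell}, with denominator $q$ and \emph{core} $\beta^*$, if
\[ \|q(x,f(x))\|<\psi(q) \quad\text{for all } x\in\beta^*\cap\Omega. \]
The core need not be smaller than the cell.

\begin{lemma}\label{cells}
Let $I\subset\Omega$ be a closed cube. For every sufficiently large admissible $k$, the $k$-cells cover $I$.
\end{lemma}

\begin{proof}
Let $x\in I$. Since $Q_k\rho_k^d(c\delta_k)^m=1$, Minkowski's theorem gives a non-zero vector $(q,p,p')\in\Z\times\Z^d\times\Z^m$ such that
\[ 0\leq q\leq Q_k,\qquad |qx-p|\leq\rho_k,\qquad |qf(x)-Df(x)(qx-p)-p'|\leq c\delta_k. \]
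For large $k$ we have $\rho_k<1$ and $c\delta_k<1$, which forces $q\geq1$. Moreover $p/q\in\Omega$ and
\[ |qf(p/q)-p'|\leq c\delta_k+Lq(\rho_k/q)^{1+\alpha}\leq 2c\delta_k. \]
As $q\leq Q_k$, we have $\ell(q)\leq k$. So if $x'\in\Omega$ and $|x'-p/q|\leq r(q)$, then
\[ |qx'-p|\leq c\delta_{\ell(q)}<\psi(q),\qquad |qf(x')-p'|\leq(2+L)c\,\delta_{\ell(q)}<\psi(q). \]
Hence the cube of centre $p/q$ and radius $\rho_k/q$ is a $k$-cell, and it contains $x$.
\end{proof}

\paraga To a $k$-cell $\beta$ with denominator $q$ we give the weight
\[ w(\beta)=2^{-d(k-\ell(q))}. \]
It is chosen so that, whatever the size of $q$,
\begin{equation}\label{weight}
w(\beta)|\beta^*|=c^n\kappa_k|\beta| .
\end{equation}
The next lemma controls the overlaps of the cores.

\begin{lemma}\label{overlap}
Let $\K$ be a finite set of levels and $S=\sum_{k\in\K}\kappa_k$. For each $k\in\K$, let $\B_k$ be a family of pairwise disjoint $k$-cells. Then, for every cube $C$ of radius $r$,
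\[ \sum w(\beta)|\beta^*|\ll(S+1)|C|, \]
where the sum is over all $k\in\K$ and all $\beta\in\B_k$ whose core meets $C$ and has radius at most $r$.
\end{lemma}

\begin{proof}
The cells in the sum have their centres within $2r$ of the centre of $C$. Those of radius at most $r$ are contained in the concentric cube $3C$. By~(\ref{weight}) and disjointness, they contribute at most $3^dS|C|$.

At each level there are at most $3^d$ cells of radius greater than $r$, because their centres are more than $2r$ apart. Attach to such a cell the integers $i,j\geq0$ defined by
\[ i=k-\ell(q),\qquad 2^{-j-1}r<r(q)\leq2^{-j}r. \]
If $\ell(q')>\ell(q)$, then $q'>q$ and so $r(q')<r(q)/2$. Thus $j$ determines $\ell(q)$, and the pair $(i,j)$ determines $k$. These cells therefore contribute at most
\[ 3^d\sum_{i,j\geq0}2^{-di}\,2^{-dj}|C|\ll|C|. \qedhere \]
\end{proof}

\paraga We can now prove the first theorem.

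\begin{proof}[Proof of Theorem~\ref{smooth}]
Fix a closed cube $I\subset\Omega$ and a large integer $q_0$. As $k\to\infty$ along admissible levels, $\rho_k\to0$, so the part of $I$ covered by $k$-cells with denominator less than $q_0$ has measure tending to zero. Apply Lemma~\ref{cells} to the concentric cube $\frac12I$, and then Vitali's covering lemma. For every large admissible $k$, we obtain a finite family $\B_k$ of pairwise disjoint $k$-cells, with denominators at least $q_0$, such that
\[ |I|\ll\sum_{\beta\in\B_k}|\beta|\leq|I|. \]
Since $q_0$ and $k$ are large, we may require these cells and their cores to lie in $I$.

By~(\ref{levels}), we can choose a finite set $\K$ of such levels with $S=\sum_{k\in\K}\kappa_k\geq1$. Let
\[ \Phi=\sum_{k\in\K}\sum_{\beta\in\B_k}w(\beta)\mathbf 1_{\beta^*}. \]
By~(\ref{weight}) we have $S|I|\ll\int\Phi\ll S|I|$. Expand $\Phi^2$, and in each pair of cores apply Lemma~\ref{overlap} with $C$ equal to the larger one. This gives
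\[ \int\Phi^2\ll(S+1)\int\Phi\ll S^2|I|. \]
By the Cauchy--Schwarz inequality, $|\{\Phi>0\}|\gg|I|$.

At each point where $\Phi>0$, the inequality $\|q(x,f(x))\|<\psi(q)$ has a solution $q\geq q_0$. The implied constants depend neither on $q_0$ nor on $I$. Letting $q_0\to\infty$, we get
\[ |\{x\in I \;:\; (x,f(x))\in W(\psi)\}|\gg|I| \]
for every closed cube $I\subset\Omega$, and the result follows from the Lebesgue density theorem.
\end{proof}

\section{The rectifiable case}

Here the tangent line is no longer accurate enough, and Lemma~\ref{cells} is replaced by the crossing argument of \cite{BM}. Intersections with rational hyperplanes are also the basis of Khintchine's construction of singular vectors (see \cite{KMW}). For a statement about measure, we have to count them and show that they do not cluster too much.

\paraga A \emph{resonance} is a non-zero vector $b=(a_0,a)\in\Z\times\Z^n$. Its \emph{height} is $|a|$, and we write $b(y)=a_0+a\cdot y$. The first lemma is a counting version of Lemma~3.5 of \cite{BM}.

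\begin{lemma}\label{crossing}
Let $\Gamma$ be a continuous arc with distinct endpoints $y$ and $y'$. For all large $H$, the number of resonances of height at most $H$ which vanish somewhere on $\Gamma$ is $\gg|y-y'|H^{n+1}$.
\end{lemma}

\begin{proof}
Let $D=|y-y'|$, attained at the first coordinate, say. For fixed $a_2,\dots,a_n$, the values of $a_1$ with $|a\cdot(y-y')|<HD/4$ lie in an interval of length $H/2$. So there are $\gg H^n$ vectors $a$ with $|a|\leq H$ and $|a\cdot(y-y')|\geq HD/4$. For each of them, the continuous function $z\mapsto a\cdot z$ takes at least $HD/4-1$ integer values on $\Gamma$.
\end{proof}

\paraga The first part of the next lemma is a form of Khintchine's transference principle. It says that on a resonance of height $H$, Dirichlet's bound $Q^{-1/n}$ is replaced by a constant times $(H/Q)^{1/(n-1)}$. The second part bounds the number of resonances which pass near a point that is not well approximated.

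\begin{lemma}\label{lattice}
There exists $c_0=c_0(n)>0$ with the following property. Let $Q\geq1$, $0<\delta<1$ and $y\notin A(Q,\delta)$. Then:
\begin{itemize}
\item[(i)] no resonance satisfies $|a|\leq c_0Q\delta^{n-1}$ and $|b(y)|\leq c_0\delta^n$;
\item[(ii)] if $H>0$ and $R\geq\delta/Q$, the number of resonances with $|a|\leq H$ and $|b(y)|\leq RH$ is
\[ \ll RH^{n+1}+RH\delta^{-n}. \]
\end{itemize}
\end{lemma}

\begin{proof}
The lattice of vectors $(q/Q,(qy-p)/\delta)$, with $(q,p)\in\Z^{n+1}$, has no non-zero point in $(-1,1)^{n+1}$. Its dual is the lattice $\Lambda$ of vectors $(Qb(y),-\delta a)$, which has covolume $\kappa=Q\delta^n$. By Mahler's theorem, the product of the first minimum of a lattice and the last minimum of its dual is bounded in terms of the dimension (\cite{Ca}, Chapter~VIII). So $\Lambda$ contains $n+1$ independent vectors of length $\ll1$. Any non-zero sublattice of $\Lambda$ can be completed to full rank by some of these vectors, and hence has covolume $\gg\kappa$ in its span. For sublattices of rank one, this gives~(i).

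The resonances in~(ii) correspond to the non-zero points of $\Lambda$ in a centred box $K$ with one half-side equal to $X=RHQ$ and $n$ half-sides equal to $Y=H\delta\leq X$. Suppose that there are such points, and let $V$ be their span, of dimension $j\geq1$. When the lattice points of a symmetric convex body span the space, their number is at most a dimensional constant times the ratio of volume to covolume (\cite{TV}, Lemma~3.26). The $j$-dimensional volume of $K\cap V$ is $\ll XY^{j-1}$. So the number of points is
\[ \ll XY^{j-1}/\kappa\leq X(1+Y^n)/\kappa=RH\delta^{-n}+RH^{n+1}. \qedhere \]
\end{proof}

\paraga It remains to compare the two counts.

\begin{proof}[Proof of Theorem~\ref{rough}]
At almost every parameter, $\gamma$ has a derivative of Euclidean length one. Let $I$ be a small closed interval centred at such a parameter, so that the endpoints of $\gamma(I)$ are at distance $\gg|I|$. Put
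\[ A_k=A(Q_k,\delta_k),\qquad H_k=c_0Q_k\delta_k^{n-1},\qquad r_k=\delta_k/Q_k, \]
so that
\[ r_{k+1}\leq r_k/2,\qquad r_kH_k=c_0\delta_k^n,\qquad r_kH_k^{n+1}=c_0^{n+1}\kappa_k^n. \]
Along $\frac12$-admissible levels, $H_k\to\infty$. By~(\ref{levels}), we can choose a finite set $\K$ of arbitrarily large such levels with $S=\sum_{k\in\K}\kappa_k^n\geq1$. We claim that
\begin{equation}\label{claim}
G=\Big\{s\in I \;:\; \gamma(s)\in\bigcup_{k\in\K}A_k\Big\} \quad\text{satisfies}\quad |G|\gg|I|.
\end{equation}

For each $k\in\K$ and each resonance $b$ of height at most $H_k$ which vanishes on $\gamma(I)$, mark one zero of $b\circ\gamma$ in $I$ and give this mark the mass $r_k$. Marks are counted with multiplicity. By Lemma~\ref{crossing}, their total mass is $\gg S|I|$. If $s\in I$ is within $r_k/n$ of a mark of level $k$, then $|b(\gamma(s))|\leq H_kr_k=c_0\delta_k^n$. By Lemma~\ref{lattice}(i), this implies $s\in G$.

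We may assume that $G\neq I$. Since $G$ is relatively open, each component $J$ of $G$ then has an endpoint $s_0\in I\setminus G$. Let $R=n|J|$. If $J$ contains a mark of level $k$, then $r_k\leq R$ by the above. Assuming that $J$ contains some mark, let $k'$ be the least element of $\K$ with $r_{k'}\leq R$. Every mark in $J$ has a level $k\geq k'$, and its resonance satisfies $|b(\gamma(s_0))|\leq RH_k$.

We apply Lemma~\ref{lattice}(ii) at the point $\gamma(s_0)$, with $H=H_k$ but with $(Q,\delta)=(Q_{k'},\delta_{k'})$. The marks of level $k$ in $J$ have total mass
\[ \ll r_k\big(RH_k^{n+1}+RH_k\delta_{k'}^{-n}\big)\ll|J|\big(\kappa_k^n+2^{-n(k-k')}\big). \]
Summing over $k\geq k'$ and over $J$, we obtain $S|I|\ll(S+1)|G|$, which is~(\ref{claim}).

The levels in $\K$ can be taken arbitrarily large. So the set of $s$ such that $\gamma(s)$ lies in infinitely many $A_k$ fills a fixed proportion of $I$. This set has positive lower density at almost every parameter, and therefore has full measure.
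\end{proof}

\section{Optimality in the plane}

In this section $n=2$, and we do not use the levels of Section~2. Put $\kappa=Q\delta^2$. The set $A(Q,\delta)$ is a union of small squares centred at rational points, and it has density $O(\kappa)$. We show that a graph can avoid nearly all of these squares, at a cost in Dirichlet energy which is not much larger than $\kappa^2$. We then iterate this at widely separated scales.

\paraga We first count pairs of neighbouring rational points. The denominator of a point of $\mathbb Q^2$ means its least common denominator.

\begin{lemma}\label{pairs}
Fix $0<\kappa<1$, a square $V$ of side $\eps$, and a parallelogram $B_0$ centred at the origin. Let $B=\kappa^{1/2}Q^{-3/2}B_0$. If $Q$ is large and $\kappa Q\leq X\leq Y\leq Q$, then the number of pairs of distinct rational points $z,z'$, with denominators at most $X$ and $Y$ respectively, such that $z\in V$ and $z'-z\in B$, is $\ll|V||B|X^3Y^3$.
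\end{lemma}

\begin{proof}
Write $z=p/q$ and $z'=p'/q'$ in lowest terms. The cross product of $(q,p)$ and $(q',p')$ is $j(a_0,a)$, with $j\geq1$ and $(a_0,a)$ primitive. The line $D$ with equation $a_0+a\cdot y=0$ contains $z$ and $z'$, and $ja$ is obtained by rotating $qq'(z'-z)$ through a right angle. So $a\neq0$, and $ja$ lies in the rotated copy $\tilde B$ of $XYB$. This is a dilate of a fixed parallelogram by a factor of order $Q^{1/2}$.

The same formula shows that rational points of $D$ with denominators at most $T$ are at least $|a|/T^2$ apart. Summing over dyadic $T$, the sum of $1/q$ over the possible $z\in D\cap V$ is $\ll1+\eps X/|a|$. Given $z$ and $j(a_0,a)$, the vector $(q',p')$ is determined modulo $(q,p)$, which leaves at most $2Y/q$ choices. Given $a$, there are $\ll1+\eps|a|$ values of $a_0$ for which $D$ meets $V$. The number of pairs is thus
\[ \ll Y\sum_{j\geq1}\ \sum_{a\neq0,\ ja\in\tilde B}(1+\eps|a|)(1+\eps X/|a|). \]
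The number of pairs $(j,a)$ is $\zeta(2)|\tilde B|+O(Q^{1/2}\log Q)$. So the term $\eps^2X$ in the expanded product contributes $\ll\eps^2X^3Y^3|B|$, a quantity of order $Q^3$. The other three terms contribute $O(Q^{5/2}\log Q)$.
\end{proof}

\paraga The following lemma is one step of the construction.

\begin{lemma}\label{dodge}
Let $N\geq6$, and let $\kappa>0$ be small in terms of $N$. Let $\varphi$ be an affine function on a compact interval $I$, with $|\varphi'|\leq1$, and let $\eps_0>0$. For all large $Q$, with $\delta=(\kappa/Q)^{1/2}$, there is a continuous piecewise affine function $g$ on $I$, vanishing at the endpoints, such that $|g|\leq\eps_0$ and
\[ \int_Ig'^2+\big|\{x\in I \;:\; (x,\varphi(x)+g(x))\in A(Q,2\delta)\}\big|\ll\kappa^{2-5/N}|I|. \]
\end{lemma}

\begin{proof}
We subtract $\varphi(x)$ from the second coordinate. This preserves area, and we denote the new coordinates by $(x,y)$. Put
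\[ \eps=\min(\eps_0/2,\kappa^2|I|),\qquad U=\{\operatorname{dist}(x,I)\leq\eps,\ -\eps\leq y\leq3\eps\}, \]
\[ \lambda=\kappa^{-1/N},\qquad \rho_j=4\lambda^j\delta/Q\quad(1\leq j\leq N). \]
We assume that $\lambda\geq11N$.

\smallskip
\emph{The obstacles.} Let $Z_j$ be the set of rational points of $U$ with denominator in $(Q\lambda^{-j},Q\lambda^{1-j}]$. The \emph{obstacle} of $z=(x_z,y_z)\in Z_j$ is the open square of centre $z$ and radius $\rho_j$. For large $Q$, the part of $A(Q,2\delta)$ in $I\times[0,2\eps]$ is covered by these obstacles and by $A(\kappa Q,2\delta)$. Counting the fractions with a given denominator, we find
\begin{equation}\label{single}
|U\cap A(\kappa Q,2\delta)|\ll\kappa^2|U|,\qquad \rho_j^2\,\#Z_j\ll\kappa\lambda^2|U|.
\end{equation}
For $z\in Z_j$ and $\theta\in\Theta=\{\kappa,2\kappa,4\kappa,\dots\}\cap(0,1/\lambda]$, define the box
\[ B(z,\theta)=\{|x-x_z|\leq\rho_j/\theta,\ |y-y_z|\leq30N\rho_j\}. \]
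Say that $z$ is \emph{free at $\theta$} if $B(z,\theta)$ is disjoint from $B(z',\theta)$ for every other $z'\in Z_j\cup\dots\cup Z_N$. Cover $U$ by $\ll|U|/\eps^2$ squares of side $\eps$ and apply Lemma~\ref{pairs}. Since $Q\delta^2=\kappa$, this gives
\begin{equation}\label{double}
\rho_j^2\,\#\{z\in Z_j \text{ not free at }\theta\}\ll\kappa^2\lambda^4|U|/\theta.
\end{equation}
Call $z$ \emph{blocked} if it is free at no $\theta\in\Theta$. Otherwise let $\theta_z$ be the least $\theta$ at which it is free, and put $B_z=B(z,\theta_z)$. We have $\#\Theta\ll\lambda$, so~(\ref{single}) and~(\ref{double}) yield
\begin{equation}\label{cost}
\sum_j\rho_j^2\Big(\#\{z\in Z_j\text{ blocked}\}+\sum_{z\in Z_j\text{ not blocked}}\theta_z\Big)\ll\kappa^2\lambda^5|U|.
\end{equation}
The boxes $B(z,\theta)$ shrink as $\theta$ grows. Hence, for distinct points $z\in Z_j$ and $z'\in Z_i$ which are not blocked,
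\begin{equation}\label{order}
i\geq j \ \text{ and }\ B_z\cap B_{z'}\neq\emptyset\quad\Longrightarrow\quad\theta_{z'}<\theta_z.
\end{equation}
In particular, for each $j$ the boxes $B_z$ with $z\in Z_j$ are pairwise disjoint.

\smallskip
\emph{The graph.} For $z\in Z_j$ not blocked, let
\[ b_z(x)=10\max(0,\rho_j-\theta_z|x-x_z|). \]
Given $t\in[0,\eps]$, start from the constant function $u_{N+1}=t$. For $j=N,\dots,1$, call such a point $z\in Z_j$ \emph{active} if $|u_{j+1}(x_z)-y_z|\leq4\rho_j$, and set
\[ u_j=u_{j+1}+\sum_{z\in Z_j\text{ active}}b_z . \]
We show by descending induction on $j$ that, for active $z\in Z_j$,
\begin{equation}\label{inside}
|u_{j+1}-y_z|\leq(10N+4)\rho_j\quad\text{on the support of }b_z.
\end{equation}
Suppose this holds for all indices $i>j$. Since the boxes of $Z_i$ are disjoint, the active bumps of $Z_i$ have disjoint supports. So $0\leq u_{j+1}-u_{i+1}\leq11\rho_i$, and over the support of an active $b_{z'}$, with $z'\in Z_i$, the graph of $u_{j+1}$ lies in $B_{z'}$. Now let $z\in Z_j$ be any point which is not blocked. By~(\ref{order}),
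\begin{equation}\label{slope}
|u_{j+1}'|\leq10N\theta_z\leq1\quad\text{wherever the graph of $u_{j+1}$ is in }B_z.
\end{equation}
If $z$ is active, integrating from $x_z$ shows that this graph stays in $B_z$ over the support of $b_z$ and satisfies~(\ref{inside}). This completes the induction. It follows that, for every $i$, the graph of $u_i$ lies in $B_z$ over the support of each active bump $b_z$ occurring in $u_i$.

Next we check that the graph of $u_1$ misses the obstacle of each $z\in Z_j$ which is not blocked. Let $|x-x_z|\leq\rho_j$. As $0\leq u_1-u_j\leq\rho_j$, it suffices to prove that $|u_j(x)-y_z|\geq2\rho_j$. If $z$ is active, then~(\ref{slope}) gives
\[ u_j(x)\geq y_z-5\rho_j+9\rho_j. \]
Suppose that $z$ is not active and that $|u_j(x)-y_z|<2\rho_j$. The point $(x,u_j(x))$ lies in $B_z$, hence in no other box of $Z_j$, so $u_j(x)=u_{j+1}(x)$. By~(\ref{slope}) we get $|u_{j+1}(x_z)-y_z|<3\rho_j$, a contradiction.

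\smallskip
\emph{The choice of $t$.} Each point of the plane lies in at most $N$ of the boxes $B_z$. So, given $x$ and the value $u_i(x)$, there are at most $2^N$ possible values of $t$. The map $t\mapsto u_i(x)$ is a piecewise translation. If $t$ is uniform in $[0,\eps]$, the law of $u_i(x)$ therefore has density at most $2^N/\eps$. In particular, $z\in Z_j$ is active with probability $\ll\rho_j/\eps$.

We have $\int b_z'^2=200\,\theta_z\rho_j$, and at most $N$ active bumps overlap at any point. Moreover $0\leq u_1\leq2\eps$ for large $Q$. By~(\ref{single}) and~(\ref{cost}), the expectation of
\[ \int_Iu_1'^2+\big|\{x\in I \;:\; (x,u_1(x))\in A(Q,2\delta)\}\big| \]
is $\ll\kappa^2\lambda^5|U|/\eps\ll\kappa^{2-5/N}|I|$. Choose a value of $t$ achieving this bound. To obtain $g$, replace $u_1$ on the two end subintervals of length $\eps$ by affine functions which join it to zero. This costs $\ll\eps\leq\kappa^2|I|$.
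\end{proof}

\paraga The counterexample follows by iteration.

\begin{proof}[Proof of Theorem~\ref{sharp}]
Choose $N\geq6$ with $2-5/N>\sigma$, and let $\kappa_\nu=(\nu+\nu_0)^{-1/\sigma}$ for $\nu\geq1$. Then $\sum\kappa_\nu=\sum\kappa_\nu^\sigma=\infty$, whereas $\sum\kappa_\nu^{2-5/N}$ is as small as we wish when $\nu_0$ is large.

Start from $f_0=0$ on $[0,1]$ and $Q_0=0$. Suppose that $f_{\nu-1}$ is affine on each interval of a finite partition. On each interval where its slope is at most $1$ in absolute value, apply Lemma~\ref{dodge} with $\kappa=\kappa_\nu$ and
\[ \eps_0=2^{-\nu}\min_{1\leq\mu<\nu}\delta_\mu/Q_\mu \qquad(\eps_0=1\text{ if }\nu=1). \]
We use a common integer $Q_\nu\geq2Q_{\nu-1}$, so large that $\delta_\nu=(\kappa_\nu/Q_\nu)^{1/2}$ is smaller than the preceding $\delta_\mu$. This defines $g_\nu$ on those intervals, and we put $g_\nu=0$ on the others. Let $f_\nu=f_{\nu-1}+g_\nu$, and refine the partition accordingly. Finally, set
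\[ \psi(q)=\delta_\nu\quad\text{for } Q_{\nu-1}<q\leq Q_\nu . \]
Then $S_1(\psi)=S_\sigma(\psi)=\infty$, and every point of $W(\psi)$ lies in infinitely many of the sets $A(Q_\nu,\delta_\nu)$.

The function $g_\nu'$ has mean zero on each interval of the preceding partition, so the $g_\nu'$ are orthogonal in $L^2$. Hence $f=\lim f_\nu$ is absolutely continuous, and $\int f'^2\leq1/4$ if $\nu_0$ is large. Let $E$ be the union of the intervals on which the slope has exceeded $1$ in absolute value at some step. These are never modified again, so $|f'|>1$ almost everywhere on $E$, and $|E|\leq1/4$.

We have $|f-f_\nu|\leq\delta_\nu/Q_\nu$. So $(x,f(x))\in A(Q_\nu,\delta_\nu)$ implies $(x,f_\nu(x))\in A(Q_\nu,2\delta_\nu)$. Outside $E$, this happens on a set of measure $\ll\kappa_\nu^{2-5/N}$. By the Borel--Cantelli lemma, $(x,f(x))\notin W(\psi)$ for almost every $x\notin E$. Being absolutely continuous, $f$ coincides with a $C^1$ function $F$ outside a set of measure less than $1/4$ (\cite{EG}, Section~6.6). This function $F$ has the required property.
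\end{proof}

\end{document}
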